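\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{ithm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\BN}{BN}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Unbounded Failure of the Brill--Noether Bound\\ for Stable Bundles on General Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
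By the Brill--Noether theorem, every line bundle on a general curve of genus $g$ satisfies $h^0h^1\le g$. For stable bundles of rank $r$ the same dimension count predicts $h^0h^1\le r^2g$. We prove that this prediction is not correct even up to a constant factor: a general curve of large genus carries a stable bundle, of some rank $r$ and of slope $g-1$, with
\[ h^0=h^1\ \ge\ \tfrac1{10}\, r\sqrt{g\log g}. \]
We also obtain the following.
\begin{description}
\item[Lower bounds on every curve.] Semistable bundles with this many sections exist on every smooth curve of large genus, in every characteristic.
\item[Upper bounds in all ranks.] On a very general complex curve, a semistable bundle of slope at most $g-1$ has at most $(2+o(1))\,rg/\log g$ independent sections. The previous bound was about $rg/4$. For slopes at most $(1/2-\eps)(g-1)$, the predicted inequality does hold up to a constant depending on $\eps$.
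\end{description}
\end{abstract}

\section{Introduction}\label{sec-intro}

How many sections can a stable vector bundle on a general curve have? Let $X$ be a smooth complex projective curve of genus $g$, and let $E$ be a bundle on $X$ of rank $r$ and slope $\mu(E)=\deg(E)/r$. Recall that $E$ is \emph{stable} if every non-zero proper subbundle has smaller slope, and \emph{semistable} if none has larger slope. Riemann--Roch gives the difference $h^0(E)-h^1(E)=r(\mu(E)-g+1)$, so the question is about the product of these two numbers. We measure it by the \emph{excess}
\[ \ex(E)=\frac{h^0(E)\,h^1(E)}{r^2g}. \]
Griffiths and Harris \cite{GH80} proved that line bundles on a general curve have excess at most $1$. There are two reasons to want a version of their theorem in all ranks.

\begin{description}
\item[Brill--Noether loci.] Stable bundles of rank $r$ and degree $d$ with at least $k$ independent sections form a locus whose expected dimension is the Brill--Noether number
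\[ r^2(g-1)+1-k\big(k-d+r(g-1)\big). \]
The basic problem of higher rank Brill--Noether theory is to decide when this locus is non-empty (see the survey \cite{New21}). The sign of the Brill--Noether number has long been the benchmark. It is known to give the wrong answer in some cases, which leaves the question of whether it at least gives the right order of magnitude. That is, is $\ex(E)$ bounded by an absolute constant for stable bundles on general curves?

\item[Stability conditions.] Upper bounds on $h^0(E)/r$ that do not depend on $r$ are used to prove Bogomolov--Gieseker type inequalities on threefolds. For this purpose, Feyzbakhsh, Koseki, Liu and Rekuski \cite{FKLR25} define an invariant $\BN_X$. It is the limit, as $t\to0^+$, of the supremum of $h^0(E)/r$ over stable $E$ with $|\mu(E)-(g-1)|<t$. Line bundles show that $\BN_X\ge\lfloor\sqrt g\rfloor$, and the dimension count predicts that $\sqrt g$ is the true order for a very general curve.
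\end{description}

As usual, a \emph{general} curve is one outside a proper Zariski closed subset of the moduli space $\Mg$, and a \emph{very general} curve is one outside a countable union of such subsets. Logarithms are natural.

\subsection{Our Results}

Our main theorem answers the question in the negative: the excess is unbounded.

\begin{ithm}[Unbounded excess]\label{ithm:main}
For all sufficiently large $g$, a general curve of genus $g$ carries a stable bundle $E$ of slope $g-1$ with
\[ h^0(E)=h^1(E)\ \ge\ \tfrac1{10}\sqrt{g\log g}\cdot\rank(E). \]
In particular, $\ex(E)\ge(\log g)/100$.
\end{ithm}

The bundles we construct have very large rank. Our bound on it is $\exp(O(g\log g))$.

\subsubsection{Other Slopes and Other Curves}

Theorem~\ref{ithm:main} is the symmetric case of the following statement, which we restate as Theorem~\ref{thm-ab}. The dimension count would allow only $ab\le g$ here.

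\begin{ithm}[Bundles with prescribed cohomology]\label{ithm:ab}
There is an absolute constant $c>0$ with the following property. Let $g\ge3$ and let $a,b$ be positive integers with
\begin{equation}\label{eq-ab}
ab\ \le\ \frac{g-1}{49}\,\log\frac{c\,(g-1)}{a+b}.
\end{equation}
Then a general curve of genus $g$ carries a stable bundle $E$, of some rank $r$ and of slope $g-1+a-b$, with $h^0(E)\ge ar$ and $h^1(E)\ge br$.
\end{ithm}

For example, fix a large $a$ and let $g\to\infty$. A line bundle with $a$ sections on a general curve has degree at least $(1-1/a)g$. Condition \eqref{eq-ab} holds for $b=\lfloor (g-1)\log a/(100a)\rfloor$, so stable bundles with $a$ sections per unit of rank already exist at slope $\big(1-\frac{\log a}{100a}\big)g+O(a)$.

If we ask only for semistability, Theorems~\ref{ithm:main} and~\ref{ithm:ab} hold for every smooth curve over every algebraically closed field (Theorem~\ref{thm-fields}).

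\subsubsection{Upper Bounds}

We next limit how large the excess can be. To our knowledge, the following is the first bound of the form $o(g)\cdot r$ at slope $g-1$ that is valid in all ranks.

\begin{ithm}[Sublinear bound]\label{ithm:upper}
On a very general curve of genus $g$, every semistable bundle $E$ of slope at most $g-1$ satisfies
\[ h^0(E)\le(2+o(1))\,\frac{g}{\log g}\cdot\rank(E), \]
where the $o(1)$ term depends only on $g$.
\end{ithm}

Bundles of slope slightly above $g-1$ are handled by Serre duality. So for a very general curve of large genus,
\[ \tfrac1{10}\sqrt{g\log g}\ \le\ \BN_X\ \le\ (2+o(1))\,g/\log g . \]
We do not determine the order of $\BN_X$ within this range. For small slopes we can show that the excess is bounded.

\begin{ithm}[Bounded excess for small slopes]\label{ithm:small}
For every $\eps>0$ there is a constant $C_\eps$ such that, on a very general curve of sufficiently large genus $g$, every semistable bundle $E$ of slope at most $(1/2-\eps)(g-1)$ has $h^0(E)\le C_\eps\rank(E)$. Consequently $\ex(E)=O_\eps(1)$.
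\end{ithm}

\subsection{Related Work}

The main existence theorems in higher rank are due to Teixidor i Bigas \cite{Tei91}, to Brambila-Paz, Grzegorczyk and Newstead \cite{BGN97}, and to Mercat \cite{Mer99}. Non-empty loci with negative Brill--Noether number on general curves were found by Bertram and Feinberg \cite{BF98} and by Mukai \cite{Muk95}. They consist of rank two bundles with canonical determinant, for which the corrected expected dimension is $3g-3-\binom{k+1}{2}$. This count allows excess up to $3/2$. For recent constructions of loci with negative expected dimension, see Brambila-Paz and Newstead \cite{BN26}. We know of no earlier examples on general curves whose excess is unbounded.

In the other direction, Clifford's theorem for semistable bundles \cite{BGN97} gives $h^0\le r(g+1)/2$ at slope $g-1$. Feyzbakhsh and Li \cite{FL21} improved this to $h^0<r(g/4+1+1/g)$ for curves that generate the Picard group of a K3 surface. Their bound passes to very general curves, and it is the best earlier bound we know that holds in all ranks.

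Our proofs borrow from several areas. The way we produce sections is the interference alignment scheme of Cadambe and Jafar \cite{CJ08}, from information theory. The technique of first rescaling coordinates and then comparing a trace with a Frobenius norm was used to bound ranks of matrices by Forster \cite{For02} and by Barak, Dvir, Wigderson and Yehudayoff \cite{BDWY11}. Our scaling lemma is an averaged form of a theorem of Barthe \cite{Bar98}. Lubotzky and Zelmanov \cite{LZ08} showed that subspaces expand by applying a spectral gap to their orthogonal projections, and we do the same for subbundles. Surfaces modelled on cubic graphs are due to Buser \cite{Bus78}.

The estimate behind Theorem~\ref{ithm:upper} is that of DeGeorge and Wallach \cite{DW78}, applied here to the metric of Narasimhan and Seshadri \cite{NS65}. Theorem~\ref{ithm:small} is related to the inequality of Yang and Yau \cite{YY80} between gonality and the first eigenvalue, and to its version for bundles by Arezzo, Ghigi and Loi \cite{AGL07}.

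\subsection{Organization}

Section~\ref{sec-tech} outlines the proofs. Section~\ref{sec-degree} bounds the degrees of subbundles in a sum of well separated line bundles, and Section~\ref{sec-sep} finds large families of such line bundles. Theorems~\ref{ithm:main} and~\ref{ithm:ab} are proved in Section~\ref{sec-construct}, and Theorems~\ref{ithm:upper} and~\ref{ithm:small} in Section~\ref{sec-upper}. Section~\ref{sec-fields} treats arbitrary curves and fields, and Section~\ref{sec-open} lists what remains open.

\section{Our Techniques}\label{sec-tech}

This section is informal, and the proofs do not depend on it.

\subsection{Producing Sections}

Start with $E_0=L_1\oplus\cdots\oplus L_r$, where the $L_l$ have degree $g-1$ and no cohomology. Choose points $x_1,\dots,x_m$ and $y_1,\dots,y_n$, and subspaces $V,W\subset\C^r$ of dimensions $r/3$ and $2r/3$. Define $E$ by allowing a simple pole at each $x_i$ with polar part in $V$, and requiring the value at each $y_j$ to lie in $W$.

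There is a unique section of $E_0(x_i)$ with a given polar part $u$. Its value at $y_j$ is $H_{ij}u$, for a certain \emph{diagonal} matrix $H_{ij}$. If $H_{ij}V\subset W$ for all $i,j$, then the conditions at the $y_j$ cost nothing and $h^0(E)\ge mr/3$. For unstructured matrices these inclusions would impose about $mnr^2$ conditions, which is the Brill--Noether count. Diagonal matrices commute, however. We can therefore take $V$ to consist of the polynomials in the $H_{ij}$ up to some degree, and $W$ of those up to the next degree. This needs only $r\le\exp(O(mn))$.

\subsection{Proving Stability}

The construction works for all $m$ and $n$, so the real issue is stability. Coordinate subbundles $\bigoplus_{l\in J}L_l$ do not destabilize $E$, because $V$ and $W$ are in general position with respect to the coordinates. We show that every other subbundle of $E_0$ loses degree in proportion to its distance from the coordinate ones.

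The degree lost by a subbundle is proportional to the energy of the orthogonal projection $P$ onto it. The $(l,l')$ entry of $P$ is a section of $L_l\otimes L_{l'}^{-1}$. If the line bundles are far apart, then large off-diagonal entries force large energy. A subbundle can be far from the coordinate ones algebraically while $P$ is almost diagonal. We deal with this by rescaling the summands, which preserves degrees and lets us prescribe the average diagonal of $P$.

The separation we need is a spectral gap $\eta$ of order $(m+n)/g$. On a suitable surface there are $(1/\eta)^{\Omega(g)}$ line bundles with pairwise gap $\eta$. Comparing this with $r\le\exp(O(mn))$ gives condition \eqref{eq-ab}, and explains the logarithm.

\subsection{Upper Bounds}

Having a semistable bundle with given invariants is a closed condition on the curve. So it is enough to find one curve on which the bounds hold. With the Narasimhan--Seshadri metric, all stable bundles of a given rank and slope are locally isometric, and their sections obey a mean value inequality that does not involve the rank. We apply this inequality on a surface of large systole for Theorem~\ref{ithm:upper}, and on a surface with a large spectral gap for Theorem~\ref{ithm:small}.

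\section{Degree of Subbundles}\label{sec-degree}

From now on a complex curve $X$ of genus $g\ge2$ carries its hyperbolic metric, of area $|X|=4\pi(g-1)$. Integrals are taken with respect to area, and $\lambda_1(X)$ is the first positive eigenvalue of the Laplacian. A line bundle $M$ of degree zero has a flat Hermitian metric, unique up to a constant factor. Using its connection $\nabla$, we put
\[ \lambda(M)=\inf_u\frac{\int_X|\nabla u|^2}{\int_X|u|^2}, \]
where $u$ ranges over the non-zero smooth sections of $M$. Complex conjugation shows that $\lambda(M^{-1})=\lambda(M)$.

\begin{define}[Separated family]\label{def-sep}
Line bundles $L_1,\dots,L_r$ of the same degree on $X$ are \emph{$\eta$-separated} if $\lambda_1(X)>\eta$ and $\lambda(L_l\otimes L_{l'}^{-1})>\eta$ for all $l\ne l'$.
\end{define}

\begin{define}[Spread]
Let $F\subset L_1\oplus\cdots\oplus L_r$ be a subbundle of rank $f$. For $I\subset[r]$, let $\rho(I)$ be the generic rank of the projection $F\to\bigoplus_{l\in I}L_l$. This is the rank function of a matroid, whose \emph{bases} are the sets $B$ with $|B|=\rho(B)=f$. The \emph{spread} of $F$ is
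\[ \spr(F)=\max\{|B\setminus B'| : B,B'\text{ are bases}\}. \]
\end{define}

\begin{thm}[Degree bound]\label{thm-degree}
Let $L_1,\dots,L_r$ be $\eta$-separated line bundles of degree $d$, where $\eta>0$. Every subbundle $F\subset L_1\oplus\cdots\oplus L_r$ of rank $f\ge1$ satisfies
\[ \deg F\ \le\ fd-\frac{\eta\,(g-1)}{2}\,\spr(F). \]
\end{thm}

\subsection{Preliminaries for the Proof of Theorem~\ref{thm-degree}}

Tensoring with $L_1^{-1}$, we may assume that $d=0$. We give each $L_l$ a flat metric and take the direct sum to be orthogonal. Norms of endomorphisms are Frobenius norms. We use the Chern--Weil formula for subbundles (see \cite[Lemma 3.2]{Sim88}) in the following form.

\begin{fact}\label{fact-CW}
Let $F$ be a holomorphic subbundle of a flat Hermitian bundle on $X$, and let $P$ be the orthogonal projection onto $F$. Then
\[ \deg F=-\frac1{4\pi}\int_X|\nabla P|^2 . \]
\end{fact}

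\begin{define}[Scaling]
For $w\in\R^r$, let $F^w$ be the image of $F$ under the automorphism that multiplies $L_l$ by $e^{w_l/2}$. Let $P^w$ be the orthogonal projection onto $F^w$, and let
\[ p_l(w)=\frac1{|X|}\int_XP^w_{ll} \]
be the average of its $l$'th diagonal entry.
\end{define}

Since $F^w$ is isomorphic to $F$, the two have the same degree.

\begin{lem}\label{lem-scale}
Let $B,B'$ be bases and let $q=(\mathbf 1_B+\mathbf 1_{B'})/2\in\R^r$. Then $q$ lies in the closure of $\{p(w):w\in\R^r\}$.
\end{lem}
\begin{proof}
For $z\in X$, choose a unit vector in the fiber of each $L_l$ at $z$. Let $U_z$ be an $r\times f$ matrix whose columns form an orthonormal basis of $F_z$ in these coordinates. Define
\[ \Phi(w)=\frac1{|X|}\int_X\log\det\big(U_z^*\diag(e^{w})\,U_z\big). \]
The integrand does not depend on the choices, and it is smooth in $(z,w)$. If $u_l$ is the $l$'th row of $U_z$, the derivative of the integrand with respect to $w_l$ is
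\[ e^{w_l}\,u_l\big(U_z^*\diag(e^w)U_z\big)^{-1}u_l^*=P^w_{ll}(z). \]
Hence the gradient of $\Phi$ is $p(w)$.

Let $\Delta_B(z)$ be the minor of $U_z$ with rows in $B$. By the Cauchy--Binet formula, the determinant in the definition of $\Phi$ is at least $|\Delta_B(z)|^2\exp\langle\mathbf 1_B,w\rangle$. The function $|\Delta_B|$ is the norm of a non-zero holomorphic map $\det F\to\bigotimes_{l\in B}L_l$, so its logarithm is integrable. Thus $\Phi(w)-\langle\mathbf 1_B,w\rangle$ is bounded below. The same holds for $B'$, and therefore $\Psi(w)=\Phi(w)-\langle q,w\rangle$ is bounded below.

For any $\eps>0$, the function $\Psi(w)+\eps\sqrt{1+\|w\|^2}$ attains its minimum. At a minimum point the gradient of $\Psi$ has norm at most $\eps$, that is, $\|p(w)-q\|\le\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-degree}}

Fix $w$, and write $P=P^w$ and $p=p(w)$. For $l\neq l'$, the entry $P_{ll'}$ is a section of $L_l\otimes L_{l'}^{-1}$. The function $P_{ll}-p_l$ has mean zero. By separation,
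\begin{align*}
\int_X|\nabla P|^2
&\ge\ \eta\sum_{l\ne l'}\int_X|P_{ll'}|^2+\eta\sum_l\int_X(P_{ll}-p_l)^2\\
&=\ \eta\int_X\tr(P^2)-\eta\,|X|\,\|p\|^2\ =\ \eta\,|X|\,\big(f-\|p\|^2\big).
\end{align*}
Fact~\ref{fact-CW} now gives $\deg F\le-\eta(g-1)(f-\|p(w)\|^2)$ for every $w$.

Let $t=\spr(F)$, and choose bases with $|B\setminus B'|=t$. The vector $q$ of Lemma~\ref{lem-scale} has $f-t$ entries equal to $1$, it has $2t$ entries equal to $1/2$, and its other entries are zero. So $f-\|q\|^2=t/2$. Letting $p(w)$ tend to $q$ proves the theorem. \qed

\section{Large Separated Families}\label{sec-sep}

Here we show that an open set of curves carries very large separated families.

\begin{thm}\label{thm-sep}
There is an absolute constant $c_0>0$ such that, for every $g\ge3$, there is a non-empty set $\mathcal U_g\subset\Mg$, open in the classical topology, with the following property. If $X\in\mathcal U_g$, $0<\eta<c_0$ and
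\[ 1\le r\le(c_0/\eta)^{(g-1)/2}, \]
then the $\eta$-separated families form a non-empty open subset of $\Pic^{g-1}(X)^r$, again in the classical topology.
\end{thm}

\subsection{Preliminaries for the Proof of Theorem~\ref{thm-sep}}

We first solve the corresponding problem on a graph. Let $G$ be a simple cubic graph with $\nu=2g-2$ vertices and $3g-3$ edges. Orient the edges arbitrarily, and write $e^+$ and $e^-$ for the ends of $e$. A \emph{labeling} $\chi$ assigns a complex number $\chi_e$ of modulus one to each edge. For a complex function $u$ on the vertices, put
\[ Q_\chi(u)=\sum_e|u_{e^+}-\chi_eu_{e^-}|^2 . \]
Cubic expanders exist on every even number $\nu\ge4$ of vertices (by \cite{Bol88} and Cheeger's inequality). So there is an absolute constant $\beta\in(0,1]$ such that, for each $g\ge3$, we can fix $G$ with
\begin{equation}\label{eq-expander}
Q_1(u)\ge\beta\|u\|^2\qquad\text{whenever }\textstyle\sum_vu_v=0 .
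\end{equation}
Call $\chi$ \emph{$\gamma$-good} if $Q_\chi(u)\ge\gamma\|u\|^2$ for all $u$. The first step in the next proof is the rounding argument of Bandeira, Singer and Spielman \cite{BSS13}.

\begin{lem}\label{lem-good}
There is an absolute constant $C_1$ such that, for $0<\gamma\le\beta/2$, a uniformly random labeling fails to be $\gamma$-good with probability at most $(C_1\gamma)^{(g-1)/2}$.
\end{lem}
\begin{proof}
Suppose that $\|u\|^2=\nu$ and $Q_\chi(u)<\gamma\nu$. Write $u_v=\alpha_v\zeta_v$ with $\alpha_v\ge0$ and $|\zeta_v|=1$, and let $\bar\alpha$ be the mean of the $\alpha_v$. The triangle inequality gives $Q_1(\alpha)\le Q_\chi(u)$. By \eqref{eq-expander},
\[ \nu(1-\bar\alpha^2)=\sum_v(\alpha_v-\bar\alpha)^2\le\gamma\nu/\beta, \]
and in particular $\bar\alpha^2\ge1/2$. For each edge,
\[ \bar\alpha\,|\zeta_{e^+}-\chi_e\zeta_{e^-}|\le|u_{e^+}-\chi_eu_{e^-}|+|\alpha_{e^+}-\bar\alpha|+|\alpha_{e^-}-\bar\alpha| . \]
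Squaring and summing, we get $Q_\chi(\zeta)\le6(1+3/\beta)\gamma\nu$.

Now replace each $\zeta_v$ by a nearest $N$'th root of unity, where $N=\lceil\gamma^{-1/2}\rceil\le2\gamma^{-1/2}$. This moves each $\zeta_v$ by at most $\pi\sqrt\gamma$. We conclude that if $\chi$ is not $\gamma$-good, then one of $N^\nu$ fixed vectors $\zeta$ satisfies $Q_\chi(\zeta)\le C\gamma\nu$, where $C$ is an absolute constant.

For a fixed $\zeta$ and a random $\chi$, the terms of $Q_\chi(\zeta)$ are independent. Each is distributed as $|e^{i\theta}-1|^2$ with $\theta$ uniform in $[-\pi,\pi]$. Since $|e^{i\theta}-1|\ge2|\theta|/\pi$, the expectation of $\exp(-|e^{i\theta}-1|^2/\gamma)$ is at most $\sqrt\gamma$. Markov's inequality gives
\[ \Pr\big[Q_\chi(\zeta)\le C\gamma\nu\big]\le e^{C\nu}\gamma^{(3g-3)/2}. \]
Summing over $\zeta$ bounds the failure probability by $(2e^C)^{2g-2}\gamma^{(g-1)/2}$.
\end{proof}

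\subsection{Proof of Theorem~\ref{thm-sep}}

Take a hyperbolic pair of pants $Y_v$ for each vertex of $G$, and glue these along the edges of $G$. We allow arbitrary twists, and arbitrary boundary lengths in $(1,2)$. By Fenchel--Nielsen coordinates, the resulting surfaces form a non-empty open set $\mathcal U_g\subset\Mg$. Fix $X\in\mathcal U_g$.

A labeling $\chi$ defines a flat unitary line bundle $M_\chi$ on $X$. It is trivial on each $Y_v$. Along the circle corresponding to $e$, the value of a section on $Y_{e^+}$ is $\chi_e$ times its value on $Y_{e^-}$. Note that $M_\chi\otimes M_{\chi'}^{-1}=M_{\chi/\chi'}$.

\begin{claim}\label{cla-transfer}
There is an absolute constant $C_2$ such that $\lambda_1(X)>\beta/C_2$, and such that $\lambda(M_\chi)>\gamma/C_2$ whenever $\chi$ is $\gamma$-good with $0<\gamma\le1$.
\end{claim}
\begin{proof}
Pairs of pants $Y$ with boundary lengths in $[1,2]$ form a compact family, so the Poincar\'e and trace inequalities hold on them with a uniform constant $C$. That is, if $u_Y$ and $u_\Gamma$ are the means of a function $u$ over $Y$ and over a boundary circle $\Gamma$, then
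\[ \int_Y|u-u_Y|^2\le C\int_Y|\nabla u|^2,\qquad|u_\Gamma-u_Y|^2\le C\int_Y|\nabla u|^2 . \]
Let $u$ be a section of $M_\chi$, and let $\hat u_v$ be its mean over $Y_v$. The means of $u$ over the two sides of the circle corresponding to $e$ differ by the factor $\chi_e$. So the second inequality gives $Q_\chi(\hat u)\le6C\int_X|\nabla u|^2$. Each $Y_v$ has area $2\pi$. If $\chi$ is $\gamma$-good, then
\[ \int_X|u|^2=\sum_v\int_{Y_v}|u-\hat u_v|^2+2\pi\|\hat u\|^2\le\Big(C+\frac{12\pi C}{\gamma}\Big)\int_X|\nabla u|^2 . \]
This proves the second assertion with $C_2=40C$. If $\chi=1$ and $u$ has mean zero, then $\sum_v\hat u_v=0$, and the same computation with \eqref{eq-expander} proves the first.
\end{proof}

Set $c_0=\min\{\beta/(2C_2),\,1/(C_1C_2)\}$ and $\gamma=C_2\eta$. Then $\gamma\le\beta/2$ and $\lambda_1(X)>\eta$. We choose labelings $\chi^1,\dots,\chi^r$ one at a time. Suppose that $j<r$ of them have been chosen, and let $\chi$ be uniformly random. By Lemma~\ref{lem-good}, the probability that some $\chi/\chi^l$ with $l\le j$ is not $\gamma$-good is at most
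\[ j\,(C_1\gamma)^{(g-1)/2}\le j\,(\eta/c_0)^{(g-1)/2}<1 . \]
So we can arrange that $\chi^{l'}/\chi^{l}$ is $\gamma$-good for all $l<l'$. By Claim~\ref{cla-transfer}, the bundles $M_{\chi^l}$ are $\eta$-separated. So are their tensor products with a fixed line bundle of degree $g-1$.

It remains to check openness. Flat unitary line bundles are given by connections $d+i\omega$, with $\omega$ a real harmonic $1$-form. Replacing $\omega$ by $\omega'$ changes $\sqrt{\lambda}$ by at most $\sup|\omega-\omega'|$. So $\lambda$ is continuous on $\Pic^0(X)$, and the strict inequalities of Definition~\ref{def-sep} define an open set. \qed

\section{Bundles with Many Sections}\label{sec-construct}

We can now prove the main result, together with a bound on the rank.

\begin{thm}[Restatement of Theorem~\ref{ithm:ab}]\label{thm-ab}
Let $c=c_0/6$, with $c_0$ as in Theorem~\ref{thm-sep}. Let $g\ge3$, and let $a,b$ be positive integers satisfying \eqref{eq-ab}. Then a general curve of genus $g$ carries a stable bundle $E$ of rank $r\le3\cdot13^{9ab}$ and slope $g-1+a-b$, with $h^0(E)\ge ar$ and $h^1(E)\ge br$.
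\end{thm}

\subsection{Preliminaries for the Proof of Theorem~\ref{thm-ab}}

For $J\subset[r]$, let $\C^J\subset\C^r$ be the space of vectors supported on $J$.

\begin{define}[Uniform subspace]
A subspace $Z\subset\C^r$ is \emph{uniform} if its projection to every set of $\dim Z$ coordinates is an isomorphism. In that case $\dim(Z\cap\C^J)=\max\{0,\,|J|+\dim Z-r\}$ for every $J$.
\end{define}

\begin{lem}\label{lem-eval}
Let $\mathcal Z$ be a space of regular functions on an irreducible variety $T$, with $\dim\mathcal Z=k\le r$. For $(\tau_1,\dots,\tau_r)$ in a non-empty Zariski open subset of $T^r$, evaluation at these points maps $\mathcal Z$ isomorphically onto a uniform subspace of $\C^r$.
\end{lem}
\begin{proof}
Evaluations at points span the dual of $\mathcal Z$, so some $k$ of them form a basis. Hence each $k\times k$ minor of the evaluation matrix is a non-zero function on the irreducible variety $T^r$. Take the complement of their zero sets.
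\end{proof}

The next lemma says that a subbundle of small spread cannot meet a uniform subspace in much more than a proportional share, at any point of the curve. We use the matroid union theorem (see \cite{Oxl11}): in a matroid on $[r]$ with rank function $\rho$, the largest union of two bases has size $\min_{I\subset[r]}\big(r-|I|+2\rho(I)\big)$.

\begin{lem}\label{lem-meet}
Let $F\subset L_1\oplus\cdots\oplus L_r$ be a subbundle of rank $f$, with $0<f<r$. Let $z\in X$, and identify the fiber of each $L_l$ at $z$ with $\C$ in any way. If $Z\subset\C^r$ is uniform of dimension $\theta r$, with $0<\theta<1$, then
\[ \dim(F_z\cap Z)<\theta f+\spr(F). \]
\end{lem}
\begin{proof}
Let $t=\spr(F)$. The largest union of two bases has size $f+t$. So there is a set $I$, with complement $J$ and rank $\rho=\rho(I)$, such that $|J|+2\rho=f+t$.

The kernel of $F\to\bigoplus_{l\in I}L_l$ is a subbundle of $F$ of rank $f-\rho$, because the image is torsion free. Its fiber at $z$ lies in $\C^J$ and has codimension $\rho$ in $F_z$. In particular $|J|\ge f-\rho$, which gives $\rho\le t$. By uniformity, $\dim(Z\cap\C^J)\le\theta|J|$, and this inequality is strict if $0<|J|<r$. Therefore
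\[ \dim(F_z\cap Z)\le\rho+\theta|J|=\theta f+\theta t+(1-2\theta)\rho\le\theta f+\max\{\theta,1-\theta\}\,t . \]
This proves the lemma when $t\ge1$. When $t=0$ we have $\rho=0$ and $|J|=f$, so the first inequality is strict.
\end{proof}

Finally, we record a standard way to pass from special curves to general ones. It relies on Langton's theorem \cite{Lan75}: for a smooth projective curve over a discrete valuation ring, a semistable bundle on the generic fiber extends to a bundle whose restriction to the special fiber is semistable.

\begin{lem}\label{lem-closed}
Fix $g,r,d,k$. The set of curves that carry a semistable bundle of rank $r$ and degree $d$ with $h^0\ge k$ is Zariski closed in $\Mg$. The set of curves that carry a stable one is constructible.
\end{lem}
\begin{proof}
Work over the Hilbert scheme of smooth tricanonical curves, of which $\Mg$ is a geometric quotient. Semistable bundles of rank $r$ and degree $d$ form a bounded family, so they all occur in one relative Quot scheme. Stability and semistability are open conditions there \cite{HL10}, and $h^0\ge k$ is a closed condition. By Chevalley's theorem both sets are constructible. By Langton's theorem and the semicontinuity of $h^0$, the first set is also stable under specialization. Hence it is closed.
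\end{proof}

\subsection{Proof of Theorem~\ref{thm-ab}}

We construct the bundle on every $X\in\mathcal U_g$. This is enough. Only finitely many ranks are allowed, so by Lemma~\ref{lem-closed} the curves that carry a bundle as in the theorem form a constructible set. Since $\Mg$ is irreducible, a constructible set that contains $\mathcal U_g$ contains a non-empty Zariski open set.

Fix $X\in\mathcal U_g$, and put
\[ m=3a,\qquad n=3b,\qquad\eta=\frac{2(m+n)}{g-1}. \]
Choose distinct points $x_1,\dots,x_m,y_1,\dots,y_n\in X$, and a local coordinate at each $x_i$.

\paragraph{Functions on the Picard variety.}
Fix a Poincar\'e bundle on $X\times\Pic^{g-1}(X)$. Let $T\subset\Pic^{g-1}(X)$ be a non-empty affine open set, disjoint from the theta divisor, such that the Poincar\'e bundle is trivial on each $\{x_i\}\times T$ and each $\{y_j\}\times T$. Fix such trivializations. For $L\in T$, values at $y_j$ and polar parts of simple poles at $x_i$ are now complex numbers.

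Since $H^0(L)=H^1(L)=0$, there is a unique section $\sigma_{i,L}\in H^0(L(x_i))$ with polar part $1$ at $x_i$. Put
\[ H_{ij}(L)=\sigma_{i,L}(y_j). \]
By cohomology and base change, each $H_{ij}$ is a regular function on $T$.

\begin{claim}\label{cla-align}
There are an integer $v$ with $1\le v\le13^{mn}$, and spaces $\mathcal V,\mathcal W$ of regular functions on $T$ of dimensions $v$ and $2v$, such that $H_{ij}\mathcal V\subset\mathcal W$ for all $i,j$.
\end{claim}
\begin{proof}
Let $s=mn$, and let $\mathcal V_k$ be the space of functions given by polynomials of degree at most $k$ in the $s$ functions $H_{ij}$. Then $\dim\mathcal V_0=1$ and
\[ \dim\mathcal V_{4s}\le\binom{5s}{s}\le\Big(\frac{5^5}{4^4}\Big)^s<13^s<2^{4s}. \]
So $\dim\mathcal V_{k+1}\le2\dim\mathcal V_k$ for some $k<4s$. Take $\mathcal V=\mathcal V_k$, and let $\mathcal W$ be any space of regular functions of dimension $2\dim\mathcal V$ that contains $\mathcal V_{k+1}$.
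\end{proof}

\paragraph{The line bundles.}
Let $r=3v$. Since $c_0/\eta=c(g-1)/(a+b)$, condition \eqref{eq-ab} implies $\eta<c_0$. It also gives
\[ \log r\le\log3+9ab\log13\le\frac{49}{2}\,ab\le\frac{g-1}{2}\log\frac{c_0}{\eta}. \]
By Theorem~\ref{thm-sep}, the $\eta$-separated families form a non-empty classical open subset of $\Pic^{g-1}(X)^r$. Such a set meets every non-empty Zariski open subset. By Lemma~\ref{lem-eval}, we can therefore choose $\eta$-separated $L_1,\dots,L_r\in T$ at which $\mathcal V$ and $\mathcal W$ evaluate to uniform subspaces $V,W\subset\C^r$, of dimensions $r/3$ and $2r/3$.

\paragraph{The bundle.}
Let $E_0=L_1\oplus\cdots\oplus L_r$. Let $E\subset E_0(x_1+\cdots+x_m)$ be the sheaf of sections whose polar part at each $x_i$ lies in $V$ and whose value at each $y_j$ lies in $W$. This is a vector bundle of rank $r$ and degree $r(g-1)+mv-nv$. Its slope is $g-1+a-b$.

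\begin{claim}
We have $h^0(E)\ge ar$ and $h^1(E)\ge br$.
\end{claim}
\begin{proof}
For $i\in[m]$ and $\varphi\in\mathcal V$, consider the section $\big(\varphi(L_l)\,\sigma_{i,L_l}\big)_{l\in[r]}$ of $E_0(x_i)$. Its polar part at $x_i$ is $(\varphi(L_l))_l\in V$, and it has no other pole. Its value at $y_j$ is $((H_{ij}\varphi)(L_l))_l$, which lies in $W$ by Claim~\ref{cla-align}. So it is a section of $E$.

Sums of these sections realize every choice of polar parts in $V^m$. Hence $h^0(E)\ge mv=ar$. Riemann--Roch then gives $h^1(E)=h^0(E)-(a-b)r\ge br$.
\end{proof}

\begin{claim}
The bundle $E$ is stable.
\end{claim}
\begin{proof}
Let $F'\subset E$ be a subbundle of rank $f$, with $0<f<r$. Let $F\subset E_0$ be the subbundle with the same generic fiber, and let $t=\spr(F)$. Then $F'$ consists of the sections of $F(x_1+\cdots+x_m)$ with polar parts in $F_{x_i}\cap V$ and values in $F_{y_j}\cap W$. Thus
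\[ \deg F'=\deg F+\sum_{i=1}^m\dim(F_{x_i}\cap V)-\sum_{j=1}^n\big(f-\dim(F_{y_j}\cap W)\big). \]
By Theorem~\ref{thm-degree} and the choice of $\eta$, we have $\deg F\le f(g-1)-(m+n)t$. By Lemma~\ref{lem-meet},
\[ \dim(F_{x_i}\cap V)<f/3+t,\qquad\dim(F_{y_j}\cap W)<2f/3+t . \]
When we substitute these bounds, the terms involving $t$ cancel, and we get
\[ \deg F'<f(g-1)+\frac{(m-n)f}{3}=f\,\mu(E).\qedhere \]
\end{proof}

The two claims complete the proof of Theorem~\ref{thm-ab}. \qed

\subsection{Proof of Theorem~\ref{ithm:main}}

Take $a=b=\lceil\frac1{10}\sqrt{g\log g}\rceil$. The left side of \eqref{eq-ab} is $(\frac1{100}+o(1))\,g\log g$, and the right side is $(\frac1{98}-o(1))\,g\log g$. So Theorem~\ref{thm-ab} applies for all large $g$. \qed

\section{Upper Bounds in All Ranks}\label{sec-upper}

We prove two estimates that hold on any hyperbolic surface, and then apply each to a well chosen surface. Let $\sys(X)$ be the length of a shortest closed geodesic on $X$.

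\begin{prop}\label{prop-sys}
Every semistable bundle $E$ of rank $r$ and slope at most $g-1$ on $X$ satisfies
\[ h^0(E)\le\frac{r\,(g-1)}{2\log\cosh(\sys(X)/4)} . \]
\end{prop}

\begin{prop}\label{prop-gap}
For every $\eps\in(0,1/2)$ there is a constant $C_\eps$ with the following property. If $\lambda_1(X)\ge(1-\eps^2)/4$, then every semistable bundle $E$ of rank $r$ and slope at most $(1/2-\eps)(g-1)$ on $X$ satisfies $h^0(E)\le C_\eps r$.
\end{prop}

\subsection{Preliminaries for the Proofs of the Propositions}

A semistable bundle has a filtration with stable quotients of the same slope, and $h^0$ is subadditive. So we may assume that $E$ is stable. We may also assume that $k=h^0(E)>0$, so that $\tau=\mu(E)/(g-1)$ is non-negative.

\begin{thm}[\cite{NS65,Don83}]
A stable bundle $E$ on $X$ has a Hermitian metric whose curvature $\Theta$ satisfies $i\Theta=\frac{2\pi\mu(E)}{|X|}\,\Omega\cdot\mathrm{Id}_E$, where $\Omega$ is the area form.
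\end{thm}

We fix this metric. For a function $u$ on $X$, let $S_Ru(z)$ be the mean of $u$ over the circle of radius $R$ around $z$, taken in the universal cover.

\begin{lem}\label{lem-mean}
Every $s\in H^0(E)$ satisfies $S_R(|s|^2)\ge\cosh(R/2)^{-2\tau}\,|s|^2$ at every point.
\end{lem}
\begin{proof}
Identify the universal cover with the disc $|\zeta|<1$, with the given point at the origin. The function $(1-|\zeta|^2)^\tau$, viewed as a metric on the trivial line bundle, has $i\Theta=(\tau/2)\,\Omega$. Also $\tau/2=2\pi\mu(E)/|X|$. So dividing the metric of $E$ by this function gives a flat metric on the disc, which has an orthonormal holomorphic frame. In that frame,
\[ |s|^2=(1-|\zeta|^2)^\tau\sum_{l=1}^r|f_l(\zeta)|^2 \]
with $f_l$ holomorphic. The sum is subharmonic, and $1-|\zeta|^2=\cosh(R/2)^{-2}$ on the circle of radius $R$.
\end{proof}

Give $H^0(E)$ the $L^2$ inner product. Let $K(z)$ be the positive semidefinite operator on $H^0(E)$ defined by $\langle K(z)s,s\rangle=|s(z)|^2$. Then
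\begin{equation}\label{eq-K}
\rank K(z)\le r,\qquad\int_XK=\mathrm{Id},\qquad\int_X\tr K=k .
\end{equation}

\begin{lem}\label{lem-sphere}
For $0<\sigma<1/2$ there is a constant $D_\sigma$ such that, if $\lambda_1(X)\ge\sigma(1-\sigma)$, then $S_R$ has $L^2$ operator norm at most $D_\sigma e^{-\sigma R}$ on functions of mean zero.
\end{lem}
\begin{proof}
The operator $S_R$ multiplies an eigenfunction of eigenvalue $\xi(1-\xi)$ by the spherical function
\[ \phi(\xi)=\frac1{2\pi}\int_0^{2\pi}\big(e^R\cos^2(\theta/2)+e^{-R}\sin^2(\theta/2)\big)^{-\xi}\,d\theta, \]
which satisfies $\phi(\xi)=\phi(1-\xi)$. For a positive eigenvalue we may take $\sigma\le\operatorname{Re}\xi\le1/2$. On the real line $\phi$ is convex and symmetric about $1/2$, so $|\phi(\xi)|\le\phi(\operatorname{Re}\xi)\le\phi(\sigma)$. Finally,
\[ \phi(\sigma)\le e^{-\sigma R}\cdot\frac1{2\pi}\int_0^{2\pi}|\cos(\theta/2)|^{-2\sigma}\,d\theta, \]
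and this integral is finite because $2\sigma<1$.
\end{proof}

\subsection{Proofs of the Propositions}

\begin{proof}[Proof of Proposition~\ref{prop-sys}]
The open disc of radius $\sys(X)/2$ around any point $z$ is embedded in $X$. Since $\tau\le1$, Lemma~\ref{lem-mean} gives, for every section $s$,
\[ \int_X|s|^2\ \ge\ |s(z)|^2\int_0^{\sys(X)/2}\frac{2\pi\sinh R}{\cosh^2(R/2)}\,dR\ =\ 8\pi\log\cosh\Big(\frac{\sys(X)}4\Big)\,|s(z)|^2 . \]
So every eigenvalue of $K(z)$ is at most $1/(8\pi\log\cosh(\sys(X)/4))$. By \eqref{eq-K}, $k$ is at most $r|X|$ times this number.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-gap}]
Fix $z$, and let $s_1,\dots,s_k$ be an orthonormal eigenbasis of $K(z)$, with eigenvalues $\kappa_j\ge0$. Then $\tr(K(z)K(z'))=\sum_j\kappa_j|s_j(z')|^2$ for all $z'\in X$. Apply Lemma~\ref{lem-mean} in the variable $z'$, and use $\cosh(R/2)\le e^{R/2}$. This gives
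\[ \tr\big(K(z)\,(S_RK)(z)\big)\ge e^{-\tau R}\,\tr\big(K(z)^2\big), \]
where $S_R$ acts on $K$ entry by entry.

Write $\|K\|^2=\int_X\tr(K^2)$. Let $\sigma=(1-\eps)/2$, so that $\sigma(1-\sigma)=(1-\eps^2)/4$. The mean of $K$ is $\mathrm{Id}/|X|$. We integrate the last inequality, split $K$ into its mean and a part of mean zero, and apply Lemma~\ref{lem-sphere} to get
\[ e^{-\tau R}\|K\|^2\le\frac{k}{|X|}+D_\sigma e^{-\sigma R}\|K\|^2 . \]
We have $\tau\le1/2-\eps<\sigma$. So we can fix $R$, depending only on $\eps$, such that
\[ \delta=e^{-(1/2-\eps)R}-D_\sigma e^{-\sigma R}>0, \]
and then $\delta\|K\|^2\le k/|X|$.

On the other hand, a Hermitian operator $K(z)$ of rank at most $r$ satisfies $(\tr K(z))^2\le r\tr(K(z)^2)$. With \eqref{eq-K} and Cauchy--Schwarz, this gives $\|K\|^2\ge k^2/(r|X|)$. Therefore $k\le r/\delta$.
\end{proof}

\subsection{Proofs of Theorems~\ref{ithm:upper} and~\ref{ithm:small}}

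Suppose that one curve $X_0$ of genus $g$ has no semistable bundle of rank $r$ and degree $d$ with $h^0\ge k$. By Lemma~\ref{lem-closed}, the curves that do have one form a proper closed subset of $\Mg$. There are countably many triples $(r,d,k)$. So any bound on $h^0$ in terms of rank and degree that holds for all semistable bundles on $X_0$ also holds on a very general curve.

For Theorem~\ref{ithm:upper} we use a theorem of Cai \cite{Cai26}: for every sufficiently large $g$, there is a closed hyperbolic surface $X_0$ of genus $g$ with $\sys(X_0)\ge\log g-12\log\log g$. For this surface $2\log\cosh(\sys(X_0)/4)\ge(1/2-o(1))\log g$, and Proposition~\ref{prop-sys} gives the theorem. (The earlier surfaces of Buser and Sarnak \cite{BS94}, with systole $\Omega(\log g)$, give the same bound with a different constant.)

For Theorem~\ref{ithm:small} we may assume $\eps<1/2$. We use a theorem of Anantharaman and Monk \cite{AM25}: for every $\eps'>0$, a Weil--Petersson random surface of genus $g$ has $\lambda_1\ge1/4-\eps'$ with probability tending to $1$ as $g\to\infty$. (Along a sequence of genera, such surfaces were first found by Hide and Magee \cite{HM23}.) So in every large genus some $X_0$ satisfies the hypothesis of Proposition~\ref{prop-gap}, which gives $h^0(E)\le C_\eps r$. If $h^0(E)>0$, then $\mu(E)\ge0$ and so $h^1(E)\le(C_\eps+g)r$. Hence the excess is bounded. \qed

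\section{Extensions to All Curves and Other Fields}\label{sec-fields}

Although the proof of stability used analysis on a particular set of Riemann surfaces, its conclusion survives specialization.

\begin{thm}\label{thm-fields}
Let $g,a,b$ be as in Theorem~\ref{thm-ab}, and let $X$ be any smooth projective curve of genus $g$ over an algebraically closed field $\F$. Then $X$ carries a semistable bundle of rank $r\le3\cdot13^{9ab}$ and slope $g-1+a-b$, with $h^0\ge ar$ and $h^1\ge br$.
\end{thm}
\begin{proof}
The bound on $h^1$ follows from the bound on $h^0$ by Riemann--Roch. Over $\C$, the curves that carry such a bundle form a closed set by Lemma~\ref{lem-closed}, and a dense set by Theorem~\ref{thm-ab}. So every complex curve carries one.

The existence of the bundle amounts to the non-emptiness of a scheme of finite type, so it is unaffected by an extension of algebraically closed fields. Every curve in characteristic zero is defined over an algebraically closed field that embeds in $\C$. This settles characteristic zero.

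In positive characteristic, lift $X$ to a smooth projective curve over the Witt vectors of $\F$. After a finite extension of this ring, the generic fiber carries a bundle of the required kind. Langton's theorem extends it to a bundle that is semistable on $X$. The rank and degree are unchanged, and $h^0$ can only increase.
\end{proof}

Some stable Jordan--H\"older factor of this bundle has at least as many sections per unit of rank. In particular, $\BN_X\ge\frac1{10}\sqrt{g\log g}$ for every smooth complex curve of large genus.

\section{Discussion and Open Problems}\label{sec-open}

The main remaining question is the order of $\BN_X$ for a very general curve, which we have placed between $\sqrt{g\log g}$ and $g/\log g$. We do not know whether the excess is always $O(\log g)$. Even an upper bound of the form $\BN_X\le g^{1-\delta}$, for some fixed $\delta>0$, is open.

Our bundles have very large rank, and the construction says nothing about a fixed rank. Is the excess on a general curve bounded when the rank is at most polynomial in $g$?

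Finally, consider slope $\tau(g-1)$ with $\tau<1$ fixed and $g\to\infty$. The dimension count predicts $h^0/r\le1/(1-\tau)+o(1)$. Theorem~\ref{ithm:ab} beats this prediction by a factor of order $\log\frac1{1-\tau}$ when $\tau$ is close to $1$. Theorem~\ref{ithm:small} shows that $h^0/r$ is bounded when $\tau<1/2$. It would be interesting to know whether $h^0/r$ is bounded for every $\tau<1$, and whether the prediction is exact for small $\tau$.

\end{document}
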